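# The covering exponent of the three-sphere is at most 5/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for $N$ coprime to $2q$, the primitive solutions of $x_1^2+x_2^2+x_3^2+x_4^2=N$ meet every cap of angular radius $\varepsilon$, in every admissible class modulo $q$, once $N\gg(q/\varepsilon)^{5+\delta}$. The previous exponent was $6$. It follows that Sarnak's covering exponent of $S^3$ is at most $5/3$, which solves his problem of showing that it is less than $2$. It also follows that the Lubotzky–Phillips–Sarnak graphs of degree $p+1$ on $n$ vertices have diameter at most $(5/3+o(1))\log_p n$, improving the constant $2$ from 1988. All results are unconditional.

## 1. Introduction

### Previous results

Burrin and Gröbner [BG1, BG2] use theta series to study how finely the rational points of height $n$ fill the sphere $S^d$. More generally, consider the points $x/\sqrt N$ with $x\in\mathbb Z^{d+1}$ and $|x|^2=N$. Sarnak [Sn] defined their covering exponent
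$$K(S^d)=\limsup_{N\to\infty}\frac{\log(\text{number of points})}{\log(1/\text{volume of the largest empty cap})}.$$
For $d=3$ one takes $N$ odd. Allowing a bounded power of $2$ makes no difference to our bounds.

Sardari [Sd1] determined $K(S^d)$ for all $d\ge4$. The case $S^3=SU(2)$ governs golden gates and Ramanujan graphs. To my knowledge, the best previous results there are the following.

* Sarnak [Sn] proved $4/3\le K(S^3)\le2$. The upper bound corresponds to caps of radius $N^{-1/6+o(1)}$. He posed the problem of showing that $K(S^3)<2$, or even that $K(S^3)=4/3$.
* Sardari [Sd1] proved strong approximation for quaternary forms, at scale $\varepsilon$ and modulus $q$, when $N\gg(q/\varepsilon)^{6+\delta}$. He showed that $6$ cannot be lowered below $4$, and conjectured that $4$ is correct.
* Browning, Kumaraswamy and Steiner [BKS] proved $K(S^3)=4/3$ assuming a twisted Linnik conjecture on sums of Kloosterman sums. They note that the known unconditional estimates do not give $K(S^3)<2$.
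* Lubotzky, Phillips and Sarnak [LPS, Theorem 5.1] proved that their Ramanujan graphs satisfy $\operatorname{diam}X^{p,q}\le2\log_p|X^{p,q}|+O(1)$. Sardari [Sd2] showed that the constant cannot in general be less than $4/3$.

### New results

An integer vector is *primitive* if its coordinates have greatest common divisor $1$.

**Theorem 1.** *For all $\delta,\eta>0$ there is a constant $C$ with the following property. Let $q\ge1$ be an integer, $0<\varepsilon\le1$, $\xi\in S^3$ and $a\in\mathbb Z^4$. Let $N$ be coprime to $2q$, and suppose that*
$$|a|^2\equiv N\pmod{q\gcd(2,q)},\qquad N\ge C(q/\varepsilon)^{5+\delta}.$$
*Then there are at least $N^{1-\eta}(\varepsilon/q)^3$ primitive $x\in\mathbb Z^4$ with*
$$|x|^2=N,\qquad x\equiv a\pmod q,\qquad |x/\sqrt N-\xi|<\varepsilon.$$

By Hensel's lemma, the congruence hypothesis is exactly local solubility. The lower bound has the expected order of magnitude up to the factor $N^{-\eta}$. Taking $q=1$, and then $N=n^2$, gives:

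**Corollary A.** *For odd $N$, the points $x/\sqrt N$ have covering radius $O_\eta(N^{-1/5+\eta})$ in $S^3$. Hence $K(S^3)\le5/3$. For odd $n$, the rational points of height exactly $n$ on $S^3$ have covering radius $O_\eta(n^{-2/5+\eta})$.*

Let $p\equiv1\pmod4$ be prime. The LPS generators are the $p+1$ integer quaternions of norm $p$ that are congruent to $1$ modulo $2$ and have positive real part. Their images in $PU(2)$ form a golden gate set. For $p=5$ these are the $V$-gates.

**Corollary B.** *For $0<\varepsilon\le 1$, every element of $PU(2)$ is within $\varepsilon$ of a word in these gates of length at most $(5+\delta)\log_p(1/\varepsilon)+O_\delta(1)$.*

The previous constant was $6$ [Sn].

**Corollary C.** *For distinct primes $p,q\equiv1\pmod4$,*
$$\operatorname{diam}X^{p,q}\le\left(\tfrac53+\delta\right)\log_p|X^{p,q}|+O_\delta(1).$$

*Proof of Corollaries B and C.* A primitive quaternion $x\equiv1\pmod2$ of norm $p^k$ is, up to sign, a product of $k$ generators [LPS, Corollary 3.2]. So Corollary B is Theorem 1 with modulus $2$, $a=1$ and $N=p^k$.

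The graph $X^{p,q}$ is the Cayley graph of $PSL_2(\mathbb F_q)$ or $PGL_2(\mathbb F_q)$, according as $p$ is or is not a square modulo $q$. Here quaternions modulo $q$ are identified with $M_2(\mathbb F_q)$, and the norm with the determinant. For all $k$ of a suitable parity, a given vertex is represented by a quaternion $a\equiv1\pmod2$ with $|a|^2\equiv p^k\pmod q$. Apply Theorem 1 with modulus $2q$ and $\varepsilon=1$. It gives a path of length $k$ from the identity to this vertex once $p^k\ge C(2q)^{5+\delta}$. Finally, $|X^{p,q}|\asymp q^3$. ∎

We do not reach the conjectured exponent $4$. The constant $C$ is ineffective, because we use Siegel's lower bound for class numbers.

### Method

As in [BG1], we expand the count in theta series and apply Deligne's bound. The gain comes from the Petersson norms. An exact identity (§4) turns a weighted sum of these norms, over all weights, into the mean square of one Jacobi theta function. That mean square is controlled by the points of a lattice in a thin tube.

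This improves the classical error term $N^{1/2}$ to $(N\varepsilon/q)^{1/2}$, apart from the contribution of at most one rational line (§5). When this line matters, its contribution is large and has to be cancelled. We do so by subtracting the theta series of a second counting problem that has the same contribution from a line. Quaternion arithmetic and the pigeonhole principle provide such a second problem with many solutions (§6).

Several ingredients have precedents. Bounding norms of theta series through their expansions at all cusps is well established; see Waibel [Wa] and the work of Blomer and Rouse cited there. The geometry of numbers is applied to theta functions by Götze [Gö] and by Khayutin, Nelson and Steiner [KNS]. The subtraction in §6 is modelled on Siegel's comparison of forms in one genus.

## 2. A smooth count

Fix a positive integer $q$ divisible by $4$, a real number $L\ge1$, and an integer $N$ coprime to $q$. Put
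$$P=qL,\qquad\text{and assume }P\le N.$$
We write $U\lesssim V$ if $U\ll_\eta N^\eta V$ for every $\eta>0$. All other implied constants are absolute unless indicated. As usual, $e(t)=e^{2\pi it}$.

Let $\mathcal A=\{a\bmod q:|a|^2\equiv N\pmod{2q}\}$. We use three standard consequences of Hensel's lemma:

* each class in $\mathcal A$ contains a solution of $|a|^2=N$ in $\mathbb Z_p^4$, for each $p\mid q$;
* $|\mathcal A|\asymp q^3$;
* for $d\mid q$, each class modulo $d$ contains $O((q/d)^3)$ elements of $\mathcal A$.

A *centre* is a pair $(a,\xi)$, where $a\in\mathbb Z^4$ reduces to an element of $\mathcal A$ and $\xi\in S^3$. Define
$$\Phi(t)=\frac1{L^2}\int_{L^2}^{2L^2}e^{\kappa(t-1)}\,d\kappa,\qquad
S(a,\xi)=\sum_{\substack{X\text{ primitive},\ |X|^2=N\\X\equiv a\ (q)}}\Phi\Big(\frac{X\cdot\xi}{\sqrt N}\Big).$$
For $\omega\in S^3$ we have
$$e^{-L^2|\omega-\xi|^2}\le\Phi(\omega\cdot\xi)\le e^{-L^2|\omega-\xi|^2/2}.\tag{1}$$
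Let $M$ be the mean of $S(a,\xi)$ over $\mathcal A\times S^3$. By Jacobi's formula there are at least $8N$ primitive vectors of norm $N$. Hence $M\gg N/P^3$.

Identify $\mathbb R^4$ with the quaternions, and let
$$\mathcal H=\mathbb Z^4\cup\big(\mathbb Z^4+(\tfrac12,\tfrac12,\tfrac12,\tfrac12)\big)=\{v\in\tfrac12\mathbb Z^4:|v|^2\in\mathbb Z\}$$
be the Hurwitz order. To a centre we attach a lattice, a Euclidean norm and a minimum:
$$\alpha=\frac aq,\qquad\Lambda=\mathbb Z\alpha+\mathcal H,\qquad\rho(x)^2=|x-(x\cdot\xi)\xi|^2+\frac{(x\cdot\xi)^2}{L^2},\qquad\lambda=\min_{0\ne x\in\Lambda}\rho(x).$$
Since $|a|^2$ is coprime to $q$, an integer $A$ satisfies $A\alpha\in\mathcal H$ only if $q\mid A$. So $\Lambda$ is the disjoint union of the cosets $A\alpha+\mathcal H$, for $A\bmod q$. Objects attached to a second centre $(a',\xi')$ carry primes.

**Theorem 2.** *For every centre:*

1. $\displaystyle|S(a,\xi)-M|\lesssim\sqrt{N/P}+\sqrt N/(P\lambda)$.
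2. *If $N\ge P^{5+\delta}$ and $N$ is large in terms of $\delta$ and $\eta$, then $S(a,\xi)\ge N^{1-\eta}/P^3$.*

*Deduction of Theorem 1.* Replace $q$ by $4q$. By local solubility, $a$ can be replaced by a lift lying in $\mathcal A$. Take $L=\varepsilon^{-1}\log N$. If $C$ is large, then $N\ge P^{5+\delta/2}$. By (1), the points outside the cap contribute $o(1)$ to $S(a,\xi)$, and each point inside contributes at most $1$. Now apply Theorem 2(2) with $\delta/2$ and $\eta/2$. We may assume $\eta$ is small. ∎

## 3. Theta series and cusp forms

Let $U_\ell$ be the Chebyshev polynomial of the second kind. Then $Z_\ell(x)=|x|^\ell U_\ell(x\cdot\xi/|x|)$ is a homogeneous harmonic polynomial of degree $\ell$ on $\mathbb R^4$. For $y=\operatorname{Im}z>0$ put
$$f_\ell(z)=\sum_{x\in\alpha+\mathbb Z^4}Z_\ell(x)\,e(z|x|^2/2).$$
We use the usual slash operator of weight $k=\ell+2$. Define three functions on $\mathbb R^4$, all supported on $\mathcal H$:
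$$\psi_1=1_{\mathbb Z^4},\qquad\psi_2(v)=(-1)^{|v|^2}1_{\mathbb Z^4}(v),\qquad\psi_3=1_{\mathcal H\setminus\mathbb Z^4}.$$

**Lemma 3.** *Let $\gamma=\begin{pmatrix}A&B\\C&D\end{pmatrix}\in SL_2(\mathbb Z)$. There is $\psi_\gamma\in\{\pm\psi_1,\pm\psi_2,\pm\psi_3\}$, depending only on $\gamma$ and equal to $\psi_1$ for $\gamma\in\Gamma(2)$, such that*
$$f_\ell|\gamma=\sum_xc_\gamma(x)Z_\ell(x)e(z|x|^2/2),\qquad c_\gamma(x)=\psi_\gamma(x-A\alpha)\,e\big(B\,\alpha\cdot x-\tfrac12AB|\alpha|^2\big).\tag{2}$$

*Proof.* For $r,s\in\mathbb R^4$ put
$$\theta[\psi;r,s]=\sum_v\psi(v)\,e\big(s\cdot(v+r/2)\big)Z_\ell(v+r)\,e(z|v+r|^2/2).$$
Substituting $z+1$ for $z$ gives
$$\theta[\psi;r,s]\Big|\begin{pmatrix}1&1\\0&1\end{pmatrix}=\theta[(-1)^{|v|^2}\psi;\,r,\,r+s].$$
Multiplication by $(-1)^{|v|^2}$ interchanges $\psi_1$ and $\psi_2$, and negates $\psi_3$.

By Hecke's identity, the Fourier transform of $Z_\ell(x)e(-|x|^2/(2z))$ is $-z^kZ_\ell(-w)e(z|w|^2/2)$. Poisson summation therefore gives
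$$\theta[\psi;r,s]\Big|\begin{pmatrix}0&-1\\1&0\end{pmatrix}=-\theta[\hat\psi;\,s,\,-r],$$
where $\hat\psi_1=\psi_1$, $\hat\psi_2=\psi_3$ and $\hat\psi_3=\psi_2$.

Writing $\gamma$ as a word in these two generators, we get $\theta[\psi_1;\alpha,0]|\gamma=\theta[\psi_\gamma;A\alpha,B\alpha]$. This is (2). For $\ell=0$, the six series $\theta[\pm\psi_i;0,0]$ are distinct, and $\theta[\psi_1;0,0]$ is modular of weight $2$ on $\Gamma(2)$. So $\psi_\gamma$ does not depend on the word, and equals $\psi_1$ on $\Gamma(2)$. ∎

In particular, $f_\ell$ is modular on $\Gamma(2q^2)$. Now consider
$$q^\ell f_\ell(2q^2z)=\sum_{X\equiv a\ (q)}Z_\ell(X)e(|X|^2z).\tag{3}$$
Slashing (3) by $\gamma\in\Gamma_0(4q^2)$ replaces $a$ by $Aa$. To see this, apply (2) to the matrix $\begin{pmatrix}A&2q^2B\\C/2q^2&D\end{pmatrix}\in\Gamma(2)$. Thus (3) is modular on
$$\Gamma=\{\gamma\in\Gamma_0(4q^2):A\equiv1\ (\mathrm{mod}\ q)\}.$$
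This group is normal in $\Gamma_0(4q^2)$ and has index $O(q^3)$ in $SL_2(\mathbb Z)$.

For a cusp form $f$ of weight $k$, let $\|f\|^2$ be the *mean* of $y^k|f|^2$ over a fundamental domain, with respect to hyperbolic measure $\mu$. This does not depend on the congruence subgroup used.

**Lemma 4.** *Let $h=\sum\hat h(n)e(nz)\in S_k(\Gamma)$, with $k\ge2$. For $n$ coprime to $q$,*
$$|\hat h(n)|^2\ll\tau(n)^2q^3\,\frac{(4\pi n)^{k-1}}{(k-2)!}\,\|h\|^2,$$
*where $\tau$ is the divisor function.*

*Proof.* The strip $0\le\operatorname{Re}z<1$, $y>1$ injects into $\Gamma\backslash\mathbb H$. Hence
$$q^3\|h\|^2\gg|\hat h(1)|^2\int_1^\infty e^{-4\pi y}y^{k-2}\,dy\ge|\hat h(1)|^2\,e^{-4\pi}\frac{(k-2)!}{(4\pi)^{k-1}}.$$
This is the case $n=1$. The Hecke operator $T_n$ is normal on $S_k(\Gamma)=\bigoplus_{\chi\bmod q}S_k(4q^2,\chi)$. By Deligne's theorem [De], its eigenvalues have modulus at most $\tau(n)n^{(k-1)/2}$, so the same bound holds for its operator norm. Apply the case $n=1$ to $T_nh$, whose first coefficient is $\hat h(n)$. ∎

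Let $\mathcal L_j^{(b)}(t)=\sum_{i=0}^j\binom{j+b}{j-i}(-t)^i/i!$ be the Laguerre polynomial. For a cusp form $f=\sum_\nu c(\nu)e(\nu z)$ of weight $k$, put
$$f^{[j]}(z)=y^{k/2}\sum_\nu c(\nu)\,\mathcal L_j^{(k-1)}(4\pi\nu y)\,e(\nu z).$$
Let $\mathcal F$ be the standard fundamental domain of $SL_2(\mathbb Z)$. Let $\mathbb E_\gamma$ denote the average over representatives of $\Gamma(2q^2)\backslash SL_2(\mathbb Z)$.

**Lemma 5.** *Let $f,\tilde f$ be cusp forms on $\Gamma(2q^2)$ of weights $k,\tilde k\ge2$, and suppose $k+2j=\tilde k+2\tilde\jmath$. Then*
$$\frac3\pi\,\mathbb E_\gamma\int_{\mathcal F}(f|\gamma)^{[j]}\,\overline{(\tilde f|\gamma)^{[\tilde\jmath]}}\,d\mu$$
*vanishes if $k\ne\tilde k$. It equals $\binom{k+j-1}j\|f\|^2$ if $f=\tilde f$.*

*Proof.* We use the standard properties of the Maass raising operators $R_m=2iy\,\partial_z+m/2$ [Bu, §2.1]. The recurrence
$$(j+1)\mathcal L_{j+1}^{(k-1)}=(k+j-t)\mathcal L_j^{(k-1)}+t\,\tfrac{d}{dt}\mathcal L_j^{(k-1)}$$
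shows that $j!\,f^{[j]}=R_{k+2j-2}\cdots R_k(y^{k/2}f)$.

The raising operators commute with the unitary slash action. So the displayed expression is the normalized inner product of $f^{[j]}$ and $\tilde f^{[\tilde\jmath]}$ on $\Gamma(2q^2)\backslash\mathbb H$. These are rapidly decreasing eigenfunctions of the Laplacian of weight $k+2j$, with eigenvalues $\frac k2(1-\frac k2)$ and $\frac{\tilde k}2(1-\frac{\tilde k}2)$. This gives the orthogonality.

On an eigenfunction of weight $m$ and eigenvalue $\frac k2(1-\frac k2)$, the operator $R_m$ multiplies the squared norm by $\frac k2(1-\frac k2)+\frac m2(1+\frac m2)$. For $m=k+2i$ this equals $(i+1)(k+i)$. Multiply over $0\le i<j$ and divide by $j!^2$. ∎

## 4. Comparing two centres

Let $W,W'$ be subspaces of $\mathbb R^4$. Two centres *agree along $W,W'$* if there is a linear isometry $\sigma$ of $W$ onto $W'$ such that
$$\sigma x\cdot\xi'=x\cdot\xi,\qquad c'_\gamma(\sigma x)=c_\gamma(x)\qquad(x\in W,\ \gamma\in SL_2(\mathbb Z)).$$
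Put
$$E(W)=\sum_{x\in\Lambda\setminus W}\rho(x)^{-2}e^{-\rho(x)^2/2}.$$

**Proposition 6.** *If two centres agree along $W,W'$, then*
$$|S(a,\xi)-S(a',\xi')|^2\lesssim\frac N{P^2}\big(E(W)+E'(W')\big).$$

*Proof.* Put $\varphi_\ell=(2\pi)^{\ell/2}(f_\ell-f'_\ell)$. We have $c_\gamma(0)=c'_\gamma(0)$ for all $\gamma$, and $Z_\ell(0)=0$ for $\ell\ge1$. So every $\varphi_\ell$ is a cusp form.

**Step 1: reduction to Petersson norms.** Gegenbauer's expansion is
$$e^{\kappa t}=\sum_{\ell\ge0}(\ell+1)U_\ell(t)\sum_{j\ge0}\frac{(\kappa/2)^{\ell+2j}}{j!\,(\ell+j+1)!}.\tag{4}$$
It gives $\Phi=\sum b_\ell U_\ell$, where
$$b_\ell=\frac{\ell+1}{L^2}\int_{L^2}^{2L^2}e^{-\kappa}\sum_{j\ge0}\frac{(\kappa/2)^{\ell+2j}}{j!\,(\ell+j+1)!}\,d\kappa>0.\tag{5}$$
We have $\sum(\ell+1)b_\ell=\Phi(1)=1$. The functions $U_\ell(\omega\cdot\xi)$ are orthonormal for the probability measure on $S^3$, so (1) gives $\sum b_\ell^2\ll L^{-3}$. Using the first fact for $\ell\ge L$ and the second for $\ell<L$, we obtain $\sum b_\ell\ll1/L$.

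Write $S(a,\xi)-S(a',\xi')=\sum b_\ell D_\ell$, where $D_\ell$ is the same difference with $U_\ell$ in place of $\Phi$. Let
$$h_\ell(z)=q^\ell(f_\ell-f'_\ell)(2q^2z)\in S_{\ell+2}(\Gamma),\qquad\text{so that}\quad\|h_\ell\|^2=\tfrac14q^{-4}(4\pi)^{-\ell}\|\varphi_\ell\|^2.$$
For $d^2\mid N$, choose $\gamma_d\in\Gamma_0(4q^2)$ whose upper left entry is inverse to $d$ modulo $q$. Remove the primitivity condition by Möbius inversion. By (3) and the sentence following it,
$$|D_\ell|\le\sum_{d^2\mid N}(N/d^2)^{-\ell/2}\,\big|\widehat{h_\ell|\gamma_d}(N/d^2)\big|.$$
Since $\|h_\ell|\gamma_d\|=\|h_\ell\|$, Lemma 4 gives $|D_\ell|^2\lesssim(N/q)\|\varphi_\ell\|^2/\ell!$, uniformly in $\ell$. By Cauchy–Schwarz,
$$|S(a,\xi)-S(a',\xi')|^2\lesssim\frac NP\,I,\qquad I:=\sum_{\ell\ge0}b_\ell\frac{\|\varphi_\ell\|^2}{\ell!}.\tag{6}$$

**Step 2: an exact formula for $I$.** For $\zeta\in\mathbb C$ put
$$\Theta_\gamma(z,\zeta)=y\sum_xc_\gamma(x)\,e(z|x|^2/2)\exp\big(2\zeta\sqrt{2\pi y}\;x\cdot\xi-\zeta^2\big).$$
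In (4), take $\kappa=2\zeta|w|$ and $t=w\cdot\xi/|w|$, and multiply by the power series of $e^{-\zeta^2}$. This gives
$$\exp(2\zeta\,w\cdot\xi-\zeta^2)=\sum_{\ell,j\ge0}\frac{(-1)^j(\ell+1)}{(\ell+j+1)!}\,\zeta^{\ell+2j}\,\mathcal L_j^{(\ell+1)}(|w|^2)\,Z_\ell(w).$$
The series defining $\Theta_\gamma$ converges locally uniformly in $\zeta$. Taking $w=\sqrt{2\pi y}\,x$, we therefore get the Taylor expansion
$$\Theta_\gamma-\Theta'_\gamma=\sum_{\ell,j\ge0}\frac{(-1)^j(\ell+1)}{(\ell+j+1)!}\,\zeta^{\ell+2j}\,(\varphi_\ell|\gamma)^{[j]}(z).$$

Average the squared modulus over the circle $|\zeta|^2=\kappa/2$. By Parseval, terms with different $\ell+2j$ do not interact. Then apply $\frac3\pi\mathbb E_\gamma\int_{\mathcal F}d\mu$. By Lemma 5 the remaining cross terms vanish, and the result is
$$\sum_{\ell,j}\frac{(\ell+1)^2(\kappa/2)^{\ell+2j}}{(\ell+j+1)!^2}\binom{\ell+j+1}j\|\varphi_\ell\|^2=\sum_\ell\frac{\|\varphi_\ell\|^2}{\ell!}\,(\ell+1)\sum_j\frac{(\kappa/2)^{\ell+2j}}{j!\,(\ell+j+1)!}.$$
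Let $\mathbb E_\zeta$ denote the average, with respect to area, over the annulus $L^2/2\le|\zeta|^2\le L^2$. Comparing with (5), we find
$$I=\frac3\pi\,\mathbb E_\gamma\int_{\mathcal F}\mathbb E_\zeta\,e^{-2|\zeta|^2}\,|\Theta_\gamma-\Theta'_\gamma|^2\,d\mu.\tag{7}$$

**Step 3: estimation.** In $\Theta_\gamma-\Theta'_\gamma$, the terms with $x\in W$ cancel those with $x\in W'$. The terms of $e^{-|\zeta|^2}\Theta_\gamma$ are supported on $A\alpha+\mathcal H$. Completing the square shows that each has modulus at most $yG(x)$, where
$$G(x)=\exp\Big(-\tfrac12\big|\sqrt{2\pi y}\,x-2(\operatorname{Re}\zeta)\xi\big|^2\Big).$$
On $\mathcal F$ we have $y\ge\sqrt3/2$. So the sum of $G$ over any translate of $\mathcal H$ is $O(1)$, and the square of any subsum is at most a constant times that subsum. Hence
$$e^{-2|\zeta|^2}|\Theta_\gamma-\Theta'_\gamma|^2\ll y^2\sum_{x\in(A\alpha+\mathcal H)\setminus W}G(x)+y^2\sum_{x\in(A\alpha'+\mathcal H)\setminus W'}G'(x).$$

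The top row of $\gamma$ is uniformly distributed over the $\gg q^2$ unimodular pairs modulo $q$. Thus each value of $A\bmod q$ has probability $O(1/q)$. The first sum therefore contributes to (7) at most a constant times
$$\frac1q\sum_{x\in\Lambda\setminus W}\int_{\sqrt3/2}^\infty\mathbb E_\zeta\,G(x)\,dy.\tag{8}$$

The variable $t=\operatorname{Re}\zeta$ lies in $[-L,L]$ and has density $O(1/L)$. For real $s$ we have $s^2/(8L^2)\le(s-2t)^2/4+1$. It follows that
$$\mathbb E_\zeta\,e^{-(s-2t)^2/2}\ll L^{-1}e^{-s^2/(8L^2)}.$$
Taking $s=\sqrt{2\pi y}\,x\cdot\xi$ gives $\mathbb E_\zeta G(x)\ll L^{-1}e^{-\pi y\rho(x)^2/4}$. Since $\pi\sqrt3/8>1/2$, the expression (8) is $O(E(W)/P)$.

The second sum is treated in the same way. So $I\ll(E(W)+E'(W'))/P$, and (6) completes the proof. ∎

## 5. Geometry of numbers and the asymptotic formula

**Lemma 7.** *For every centre:*

1. *$\lambda\ge1/(16P)$, and $E(\{0\})\ll P\log P+\lambda^{-2}$.*
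2. *If a line $W$ contains a nonzero $x_0\in\Lambda$ with $\rho(x_0)\le P^{-1/2}$, then $E(W)\ll P\log P$.*

*Proof.* Let $\lambda=\lambda_1\le\dots\le\lambda_4$ be the successive minima of $\Lambda$ with respect to $\rho$. Since $\alpha\wedge\alpha=0$, the wedge product of any $r$ vectors of $\Lambda$ lies in $\frac1{16q}\bigwedge^r\mathbb Z^4$. Passing from $|\cdot|$ to $\rho$ contracts only one direction, so it divides $r$-dimensional volumes by at most $L$. By Hadamard's inequality,
$$\lambda_1\cdots\lambda_r\ge\frac1{16P}\qquad(1\le r\le4).\tag{9}$$

For $t\ge\lambda_2$, the standard lattice point bound and (9) give
$$\#\{x\in\Lambda:\rho(x)\le t\}\ll\prod_{i=1}^4\max(1,t/\lambda_i)\ll P(t^2+t^4).$$
Also $\lambda_2\ge(16P)^{-1/2}$ by (9). Summing dyadically, we see that the vectors with $\rho(x)\ge\lambda_2$ contribute $O(P\log P)$ to $E(\{0\})$. The other vectors are multiples of a shortest vector $x_1$, and they contribute $O(\lambda^{-2})$. This proves the first part, and also the second part when $x_1\in W$.

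If $x_1\notin W$, then $\lambda_2\le\rho(x_0)\le P^{-1/2}$. So $\lambda\gg P^{-1/2}$ by (9), and the second part follows from the first. ∎

*Proof of Theorem 2(1).* Any two centres agree along $\{0\},\{0\}$. Indeed, $c_\gamma(0)=0$ unless $A=qA_1$ for an integer $A_1$, and then
$$c_\gamma(0)=\psi_\gamma(-A_1a)\,e\big(-A_1B|a|^2/(2q)\big).$$
This depends on $a$ only through $|a|^2\bmod2q$. Proposition 6 and Lemma 7 give
$$|S(a,\xi)-S(a',\xi')|\lesssim\frac{\sqrt N}P\Big(P^{1/2}+\frac1\lambda+\frac1{\lambda'}\Big).$$
Choose $(a',\xi')$ uniformly at random in $\mathcal A\times S^3$. It suffices to show that $\mathbb E(1/\lambda')\lesssim P^{1/2}$.

Put $r=P^{-1/2}$, and suppose that $0\ne x\in\Lambda'$ has $\rho'(x)<r$. Write $2x=ja'/d+v$ with $d\mid q$, $\gcd(j,d)=1$ and $v\in\mathbb Z^4$. Then $Y=2dx$ is a nonzero integer vector with
$$|Y|<2dLr,\qquad Y\equiv ja'\pmod d,\qquad\operatorname{dist}(Y,\mathbb R\xi')<2dr.$$

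Fix $d$ and $Y$. The congruence forces $j^2N\equiv|Y|^2\pmod d$, which has $\lesssim1$ solutions in units $j$. So the congruence can be satisfied with probability $\lesssim d^{-3}$. The distance condition is independent of it and has probability $O((dr/|Y|)^3)$. Therefore
$$\operatorname{Prob}(\lambda'<r)\lesssim\sum_{d\mid q}\ \sum_{0<|Y|<2dLr}\frac{r^3}{|Y|^3}\ll\sum_{d\mid q}dLr^4\lesssim\frac1P.$$
Since $1/\lambda'\le16P$ always, we obtain $\mathbb E(1/\lambda')\lesssim P^{1/2}$. ∎

From now on, assume that $N\ge P^{5+\delta}$ and that $N$ is large. Then
$$\sqrt{N/P}\le N^{-\delta/(10+2\delta)}\cdot N/P^3.\tag{10}$$
Since $M\gg N/P^3$, Theorem 2(2) follows from Theorem 2(1) when $\lambda\ge P^{-1/2}$.

## 6. Centres close to a rational line

It remains to prove Theorem 2(2) when $\lambda<P^{-1/2}$. Let $x_0\in\Lambda$ have $\rho(x_0)=\lambda$. Let $u\in\mathbb Z^4$ be a primitive vector on $\mathbb Rx_0$ with $u\cdot\xi\ge0$, and put $n=|u|^2$. Since $\Lambda\subset q^{-1}\mathbb Z^4$, we have $n\le(qL\lambda)^2\le P$.

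Using quaternion multiplication, write
$$\bar au=m+V,\qquad g=\gcd(q,V_1,V_2,V_3).$$
Here $m=a\cdot u$ is the real part and $V\in\mathbb Z^3$ is the imaginary part. No prime $p\mid q$ divides $\bar au$, since it would then divide $|a|^2u$. In particular, $\gcd(m,g)=1$.

The sum $S(a,\xi)$ and the lattice $\Lambda$ depend on $a$ only modulo $q$. We claim that the representative $a$ can be chosen so that
$$|a|^2\equiv N\pmod{8q^2},\qquad V/g\notin2\mathbb Z^3.\tag{11}$$
Start with a $p$-adic solution of $|a|^2=N$ in the given class, for each $p\mid q$. Let $2^c$ be the exact power of $2$ dividing $q$, so that $c\ge2$. Suppose the $2$-adic solution has $2^{c+1}\mid V$. Then $m$ is odd, and we multiply $a$ on the right by $\sqrt{1-4^c}+2^c\mathbf i$, taking the root congruent to $1$ modulo $2^{2c-1}$. This preserves the norm and the class of $a$, and the new $V$ is congruent to $2^c\mathbf i$ modulo $2^{c+1}$. So we may assume $2^{c+1}\nmid V$. The Chinese remainder theorem now gives (11).

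### 6.1. Centres with the same contribution from a line

**Lemma 8.** *Let $(a',\xi')$ be a centre with $|a'|^2=N$. Let $u'\in\mathbb Z^4$ be primitive, and write $\overline{a'}u'=m'+V'$. Suppose that*
$$|u'|^2=n,\qquad u'\cdot\xi'=u\cdot\xi,\qquad m'\equiv m\pmod{2qg},\qquad\gcd(q,V_1',V_2',V_3')=g.$$
*Then $|S(a,\xi)-S(a',\xi')|\lesssim\sqrt{N/P}$.*

*Proof.* We show that the centres agree along $\mathbb Ru,\mathbb Ru'$, with $\sigma u=u'$. Both lattices lie in $q^{-1}\mathbb Z^4$, so it suffices to consider $x=tu/q$ with $t\in\mathbb Z$. For $A\in\mathbb Z$ put
$$v=x-A\alpha=\frac{tu-Aa}q,\qquad v'=\frac{tu'-Aa'}q.$$

Let $j\in\{1,2\}$. As $|a|^2$ is coprime to $q$, we have $jv\in\mathbb Z^4$ if and only if $j\bar av\in\mathbb Z^4$. This holds if and only if
$$q\mid j(tm-AN)\quad\text{and}\quad q\mid jtg.$$
The conditions for $v'$ are the same. If they fail for $j=2$, then neither $v$ nor $v'$ lies in $\mathcal H$, and both coefficients in (2) vanish.

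Otherwise $q\mid2tg$, and so $q^2\mid t(m-m')$. By (11),
$$|v|^2-|v'|^2=\frac{-2At(m-m')+A^2(|a|^2-N)}{q^2}\in2\mathbb Z.$$
Hence $\psi_i(v)=\psi_i(v')$ for $i=1,2,3$. The arguments of $e(\cdot)$ in $c_\gamma(x)$ and $c_\gamma'(\sigma x)$ differ by
$$\frac{Bt(m-m')}{q^2}-\frac{AB(|a|^2-N)}{2q^2}\in\mathbb Z.$$
So $c_\gamma(x)=c'_\gamma(\sigma x)$ for every $\gamma$.

We have also shown, for every $A$, that $v\in\mathcal H$ if and only if $v'\in\mathcal H$. Thus $\sigma x_0\in\Lambda'$, and $\rho'(\sigma x_0)=\rho(x_0)<P^{-1/2}$. Lemma 7(2) therefore applies to both centres, and Proposition 6 gives the result. ∎

It remains to find one centre as in Lemma 8 for which $S(a',\xi')$ is large.

### 6.2. Many pairs in few classes

Let $\vartheta\in[0,\pi/2]$ be the angle between $u$ and $\xi$, and put $s=\vartheta+1/L$. Let $\mathcal P$ be the set of pairs $(X,u')$ of primitive vectors in $\mathbb Z^4$ such that:

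* $|X|^2=N$ and $|u'|^2=n$;
* $\bar Xu'=m'+gY$, where $m'\equiv m\pmod{4qg}$ and $Y\in\mathbb Z^3$ is primitive;
* the angle $\phi$ between $X$ and $u'$ lies in $[\vartheta+\frac1{2L},\vartheta+\frac1L]$.

**Lemma 9.** $|\mathcal P|\gtrsim Nns^2/(Lqg^2)$.

*Proof.* On the stated range of $\phi$ we have $\sin\phi\asymp s$. So $\sqrt{Nn}\cos\phi$ runs over an interval of length $\asymp\sqrt{Nn}\,s/L$. The ratio of this length to $4qg$ is $\gg\sqrt N/P^2$, which is large. Hence the interval contains
$$\gg\frac{\sqrt{Nn}\,s}{Lqg}$$
integers $m'\equiv m\pmod{4qg}$.

For each of them, put $\Delta=Nn-m'^2\asymp Nns^2$. By (11),
$$\Delta\equiv|a|^2n-m^2=|V|^2\pmod{8g^2}.$$
So $\Delta/g^2$ is a positive integer congruent to $|V/g|^2$ modulo $8$. Since $V/g\notin2\mathbb Z^3$, it is not $0$, $4$ or $7$ modulo $8$. By Gauss's three-square theorem and Siegel's class number bound [Si], such an integer $\Delta_0$ has $\gg_\eta\Delta_0^{1/2-\eta}$ primitive representations as a sum of three squares. There are therefore $\gtrsim\sqrt{Nn}\,s/g$ primitive $Y\in\mathbb Z^3$ with $|Y|^2=\Delta/g^2$.

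Each quaternion $w=m'+gY$ has norm $Nn$. It is primitive because $\gcd(m',g)=1$. We factor it in the classical way. Right ideals of $\mathcal H$ are principal, so $w\mathcal H+N\mathcal H=\beta\mathcal H$ for some $\beta$. For $p\mid N$ we have $\mathcal H\otimes\mathbb Z_p\cong M_2(\mathbb Z_p)$, and $w$ has elementary divisors $1$ and $Nn$ there. Hence $|\beta|^2=N$. After multiplying $\beta$ on the right by a unit of $\mathcal H$, we may assume $\beta\in\mathbb Z^4$. As $N$ is odd,
$$u':=\beta^{-1}w\in\mathcal H\cap N^{-1}\mathbb Z^4=\mathbb Z^4.$$
Put $X=\bar\beta$. Both $X$ and $u'$ are primitive because $w=\bar Xu'$ is. So $(X,u')\in\mathcal P$, and distinct $w$ give distinct pairs. ∎

**Lemma 10.** *As $(X,u')$ runs over $\mathcal P$, the pair $(X\bmod q,\ u')$ takes $\lesssim nq^2/g^2$ values.*

*Proof.* By Jacobi's formula there are $\lesssim n$ choices of $u'$. Fix one. From $X(m'+gY)=Nu'$ we get $mX\equiv Nu'\pmod g$. Fix an integer $j$ with $jm\equiv N\pmod g$. Then
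$$X=ju'+gb,\qquad b\in\mathbb Z^4,$$
and $X\bmod q$ is determined by $b\bmod r$, where $r=q/g$.

The congruence $X\cdot u'\equiv m\pmod{qg}$ determines $b\cdot u'$ modulo $q$. The equation
$$N=j^2n+2jg\,b\cdot u'+g^2|b|^2$$
then determines $|b|^2$ modulo $r$. Moreover, the imaginary part of $\bar bu'$ is $Y$, which is primitive. So $b$ and $u'$ are linearly independent modulo every prime.

We claim that, modulo any prime power $p^f$, there are $O(p^{2f})$ vectors $b$ that are independent of $u'$ modulo $p$ and have prescribed $b\cdot u'$ and $|b|^2$.

Let $p$ be odd. Modulo $p$ we are counting zeros of a nonzero quadratic polynomial on an affine hyperplane, and there are at most $2p^2$ of them. The gradients $u'$ and $2b$ are independent, so each has $p^{2(f-1)}$ lifts.

Let $p=2$. We may assume $f>3$. In each class modulo $4$ that contains a solution $b_0$, write $b=b_0+4w$. The conditions imply
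$$u'\cdot w\equiv b_0\cdot w+2|w|^2\equiv0\pmod{2^{f-3}}.$$
These two equations have independent gradients modulo $2$, so Hensel's lemma gives $O(2^{2f})$ solutions. This proves the claim.

By the Chinese remainder theorem, there are $\lesssim r^2$ choices of $b\bmod r$. ∎

### 6.3. End of the proof of Theorem 2(2)

By Lemmas 9 and 10, there are a vector $u'$ and a set $\mathcal X$ of vectors, all congruent modulo $q$, such that $(X,u')\in\mathcal P$ for all $X\in\mathcal X$ and
$$|\mathcal X|\gtrsim\frac{Ns^2}{Lq^3}.$$
Choose $a'\in\mathcal X$. For a unit vector $\omega$ orthogonal to $u'$, put
$$\xi'_\omega=\cos\vartheta\,\frac{u'}{\sqrt n}+\sin\vartheta\;\omega.$$
Every centre $(a',\xi'_\omega)$ satisfies the hypotheses of Lemma 8.

For $X\in\mathcal X$, write $X/\sqrt N=\cos\phi\,u'/\sqrt n+\sin\phi\,\omega_X$, with $\omega_X$ a unit vector orthogonal to $u'$. Choose $\omega$ uniformly on its $2$-sphere. Since $Ls\ge1$, the event $|\omega-\omega_X|\le1/(Ls)$ has probability $\gg(Ls)^{-2}$. When it occurs,
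$$\big|X/\sqrt N-\xi'_\omega\big|\le|\phi-\vartheta|+\sin\vartheta\,|\omega-\omega_X|\le2/L,$$
and by (1), $X$ contributes at least $e^{-4}$ to $S(a',\xi'_\omega)$. All terms of this sum are nonnegative. Averaging over $\omega$, we find some $\omega$ with
$$S(a',\xi'_\omega)\gg\frac{|\mathcal X|}{(Ls)^2}\gtrsim\frac N{P^3}.$$

By Lemma 8, $S(a,\xi)$ differs from $S(a',\xi'_\omega)$ by $\lesssim\sqrt{N/P}$. By (10), this is smaller than $N/P^3$ by a fixed power of $N$. Hence $S(a,\xi)\ge N^{1-\eta}/P^3$ for large $N$. This completes the proofs of Theorems 2 and 1. ∎
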